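\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\tEE}{\widetilde{\mathbb{E}}}
\newcommand{\SOS}{\mathrm{SOS}}
\newcommand{\inj}{\hookrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\title{A square-root sum-of-squares lower bound at every constant degree for explicit Paley-type graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit graphs on $n$ vertices, of edge density $\frac12+o(1)$ and clique number at most $(\log n)^{1+o(1)}$, on which the sum-of-squares (SOS) relaxation of the clique number has value $n^{1/2+o(1)}$ at every constant degree.
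This derandomizes the constant-degree planted clique lower bound of Barak, Hopkins, Kelner, Kothari, Moitra, and Potechin, with the optimal exponent and an unconditional integrality gap.
Adjacency is decided by the trace of a polynomial over a field of characteristic two.
For each degree and each $\eps>0$, we also prove the lower bound $p^{1/2-\eps}$ for the graph on $\FF_p$ defined by the Legendre symbol of a fixed generic polynomial.
The proof combines a deterministic criterion for SOS lower bounds, involving only signed subgraph counts, with square-root cancellation in those counts.
As a further consequence, our graphs satisfy all the graph matrix norm bounds known for random graphs, up to a factor $n^{o(1)}$.
The Paley graph itself is not covered.
\end{abstract}

\section{Introduction}

\subsection{Certifying the Clique Number of a Random Graph}

The random graph $\mathcal G(n,\frac12)$ has clique number about $2\log_2 n$, while the best bounds known to be certifiable in polynomial time have order $\sqrt n$.
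Much of the evidence that this gap is inherent comes from lower bounds on $\SOS_{2d}$, the degree $2d$ sum-of-squares relaxation of the clique number $\omega$.
After the first results of \cite{MPW,DM}, it was shown in \cite{BHKKMP} that $\SOS_{2d}\ge n^{1/2-o(1)}$ with high probability for every constant $d$.
At degree 4, the order $\sqrt n$ was recently obtained in \cite{XFQT}.

These theorems do not exhibit a particular hard graph.
For 3-XOR, explicit hard instances were found in \cite{DFHT,HL}.
For the clique problem one would like an explicit graph that resembles $\mathcal G(n,\frac12)$, provably has only small cliques, and is as hard for SOS as a random graph.

\subsection{Paley Graphs and Derandomization}

Kunisky and Yu \cite{KY} began the study of this question with the Paley graph $G_p$, proving $\SOS_4(G_p)=\Omega(p^{1/3})$.
Their result differs from the random case in three ways: it concerns only degree 4, its exponent is $1/3$, and its integrality gap is conditional on a conjectured bound for $\omega(G_p)$.
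Cochrane's recent bound $\omega(G_p)=O(p^{2/5})$ \cite{Coc} is not strong enough to remove that condition.

Kunisky and Yu also found an obstacle to going further.
The proof in \cite{BHKKMP} depends on norm bounds for graph matrices \cite{AMP}, and some of these bounds are false for $G_p$ \cite[Section 7]{KY}.

\subsection{Our Contributions}

We remove all three limitations by replacing the linear polynomial in the definition of $G_p$ with a sufficiently generic one.
Fix a list $\nu_1,\nu_2,\dots$ of the monomials in two variables, in nondecreasing order of total degree.
For $c=(c_1,\dots,c_N)$, let
\[
 f_c(x,y)=(x-y)^2\sum_{j=1}^N c_j\,\nu_j(x+y,xy).
\]
For a finite field $F$, define $s_F:F\to\{\pm1\}$ as follows.
In odd characteristic, $s_F(z)=1$ exactly when $z$ is a nonzero square.
In characteristic two, $s_F(z)=1$ exactly when $\Tr_{F/\FF_2}(z)=1$.
For $c\in F^N$, let $G(F,c)$ be the graph on $F$ in which $x\sim y$ when $s_F(f_c(x,y))=1$.

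\begin{definition}\label{def:graph}
Let $N\ge1$ and let $m$ be a positive multiple of $2^{N^2}$.
Let $\FF_{2^m}=F_1\supset F_2\supset\dots\supset F_{N+1}$ be the tower with $[F_j:F_{j+1}]=2^N$.
For $j\le N$, let $c_j$ be any element of $F_j$ outside its subfield of index two.
We set $G_{m,N}=G(\FF_{2^m},c)$.
\end{definition}

The field can be constructed deterministically in time $\mathrm{poly}(m)$ \cite{Sho}, and the $c_j$ can then be found by linear algebra.
So $G_{m,N}$ is strongly explicit: it has $n=2^m$ vertices, and adjacency is decidable in time $\mathrm{polylog}(n)$, uniformly in $N$.

\begin{theorem}\label{thm:main}
For every $d\ge1$ and $\eps>0$ there is $N_0$ such that, for all $N\ge N_0$ and all $m$ as above,
\[
 \omega(G_{m,N})\le (N+2)\log_2 n+1
 \qquad\text{and}\qquad
 \SOS_{2d}(G_{m,N})\ge n^{1/2-\eps}.
\]
Along any sequence with $N\to\infty$, however slowly, the edge density tends to $\frac12$ and $\SOS_{2d}(G_{m,N})=n^{1/2+o(1)}$ for every fixed $d$.
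\end{theorem}

The same lower bound holds for the Legendre symbol over prime fields.

\begin{theorem}\label{thm:prime}
For every $d\ge1$, every $\eps>0$, and every sufficiently large $N$, there are a nonzero polynomial $D\in\ZZ[c_1,\dots,c_N]$ and a number $p_0$ such that
\[
 \SOS_{2d}(G(\FF_p,c))\ge p^{1/2-\eps}
\]
for all primes $p\ge p_0$ and all $c\in\FF_p^N$ with $D(c)\neq0$.
In particular, any fixed $c\in\ZZ^N$ with $D(c)\ne0$ works for all large primes.
\end{theorem}

Both theorems follow from a criterion that applies to arbitrary graphs.
For a graph $G$ on $[n]$ and $x\ne y$, put $S_{xy}=1$ if $x\sim y$ and $S_{xy}=-1$ otherwise.
The \emph{signed count} of a graph $H$ is
\[
 Z_H(G)=\sum_{\phi:V(H)\inj[n]}\ \prod_{ab\in E(H)}S_{\phi(a)\phi(b)},
\]
where $\inj$ denotes an injection.
Call $G$ \emph{$(\alpha,L)$-balanced} if $|Z_H(G)|\le n^{(1-\alpha)|V(H)|}$ for every $H$ with at most $L$ vertices, none of them isolated.

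\begin{theorem}\label{thm:criterion}
For $d\ge1$ and $0<\eps<\alpha\le\frac12$, there are $L$ and $n_0$ such that every $(\alpha,L)$-balanced graph on $n\ge n_0$ vertices has $\SOS_{2d}(G)\ge n^{\alpha-3\eps}$.
\end{theorem}

Its proof uses no operator norm bounds.
Together with Chebyshev's inequality, it also gives a short proof of the constant-degree case of \cite{BHKKMP}.

For one fixed $d$, a hard graph could alternatively be found by the standard search through a sample space of bounded independence.
That search takes time $n^{C(d,\eps)}$, so it gives neither a strongly explicit graph nor one polynomial-time family for all $d$.

We prove two further results.
Section~\ref{sec:opt} shows that $N$ must grow if one family $G_{m,N}$ is to be hard at all degrees.
Section~\ref{sec:norms} shows that the norm bounds of \cite{AMP} hold for our graphs up to a factor $n^{o(1)}$.

We do not determine $\SOS_{2d}(G_p)$ for the Paley graph itself.
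The computation in \cite[Section 7]{KY} gives $Z_{C_4}(G_p)=-p(p-1)(p-3)$ for the four-cycle, so $G_p$ lacks the square-root cancellation that we use.

\section{Preliminaries and Proof Overview}

\subsection{Notations}

For an injection $\phi$ into $[n]$ and a set $E$ of edges on its domain, we write $S_\phi(E)=\prod_{ab\in E}S_{\phi(a)\phi(b)}$.
The image of a set $A$ is $\phi A$, and $x^X=\prod_{i\in X}x_i$.
A path may consist of a single vertex.

If $G$ is $(\alpha,L)$-balanced and $H$ has $v\le L$ vertices, of which $i$ are isolated, then
\begin{equation}\label{eq:iso}
 |Z_H(G)|\le n^{i+(1-\alpha)(v-i)}.
\end{equation}

\subsection{Problem Setup}

A degree $2d$ \emph{pseudoexpectation} for $G$ assigns a real number $\tEE[x^X]$ to each $X\subseteq[n]$ with $|X|\le 2d$.
We require that $\tEE[1]=1$, that $\tEE[x^X]=0$ unless $X$ is a clique, and that the matrix $(\tEE[x^{X\cup Y}])_{|X|,|Y|\le d}$ be positive semidefinite.
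It extends linearly to polynomials of degree at most $2d$ by the rule $x_i^2=x_i$.
The value $\SOS_{2d}(G)$ is the maximum of $\sum_i\tEE[x_i]$, and it is nonincreasing in $d$.

\subsection{Proof Overview}

\begin{enumerate}
\item \textbf{Reweighting.} We start from the pseudocalibrated moments of \cite{BHKKMP}, which are sums over small graphs, and give each graph a weight between $1$ and $n^\eps$.
\item \textbf{Reflection.} Cauchy--Schwarz bounds each term of the resulting quadratic form by two reflected terms. We choose the weights to be strictly log-convex under reflection. Every term is then either nonnegative or negligible compared with the largest one, which proves positivity.
\item \textbf{Fixing the coefficients.} Signed counts have square-root size on average over $c$. Deligne's theory of weights turns this into a pointwise bound outside a small algebraic set. The coefficients in Definition~\ref{def:graph} avoid that set because they have too many Galois conjugates.
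\end{enumerate}

\section{Proof of Theorem~\ref{thm:criterion}}

Set $T=\lceil 2d+(2d+2)/\eps\rceil$, $L=4T$, $k=n^{\alpha-\eps}$, and $\delta=k/n$. Then
\begin{equation}\label{eq:params}
 k\ge1,\qquad \delta n^{1-\alpha}=n^{-\eps},\qquad \delta k\le n^{-2\eps}.
\end{equation}
In this section $n$ is large, and implied constants depend only on $d$ and $T$.

\subsection{The Pseudomoments}

A \emph{diagram} $\Gamma=(V,E,I)$ is a graph with at most $2T$ vertices and a set $I$ of at most $2d$ \emph{terminals}, such that no edge joins two terminals and no vertex outside $I$ is isolated.
We allow the empty diagram.
A diagram is \emph{small} if $|V|\le T$.

In Proposition~\ref{prop:potential} we choose an isomorphism invariant $\Phi(\Gamma)\in[0,1]$ that does not depend on $n$ or $G$.
Put $w(\Gamma)=n^{\eps\Phi(\Gamma)}$ and
\begin{equation}\label{eq:moments}
 \mathcal L[x^X]=\mathbf 1\{X\text{ is a clique}\}
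 \sum_{\Gamma\text{ small}}w(\Gamma)\,\delta^{|V|}
 \sum_{\substack{\phi:V\inj[n]\\ \phi I=X}}S_\phi(E),
\end{equation}
where the outer sum is over isomorphism classes.
Our main task is to prove the following.

\begin{proposition}\label{prop:psd}
The matrix $(\mathcal L[x^{X\cup Y}])_{|X|,|Y|\le d}$ is positive semidefinite.
\end{proposition}

\subsection{Shapes and Reflections}

A \emph{shape} $\sigma=(V,E,A,B)$ is a graph with at most $2T$ vertices and two subsets $A,B$, each of size at most $d$.
We require that no edge lie inside $A$ or inside $B$, and that no vertex outside $A\cup B$ be isolated.
The shape is \emph{small} if $|V|\le T$.
Its diagram is obtained by taking $I=A\cup B$ and deleting the edges inside $I$.
We write $\Phi(\sigma)$ and $w(\sigma)$ for the values on this diagram.

\begin{definition}
A \emph{cut} of $\sigma$ is a pair $(P,Q)$ with $P\cup Q=V$, $A\subseteq P$, and $B\subseteq Q$, satisfying the following conditions with $R=P\cap Q$.
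\begin{enumerate}
\item No edge joins $P\setminus R$ to $Q\setminus R$.
\item There are $|R|$ vertex-disjoint paths from $A$ to $R$, each meeting $R$ only in its last vertex. The same holds with $B$ in place of $A$.
\end{enumerate}
\end{definition}

Every shape has a cut.
Take $R$ to be a minimum vertex set meeting all paths from $A$ to $B$.
Let $P$ consist of $R$ and all vertices reachable from $A\setminus R$ without meeting $R$, and let $Q=R\cup(V\setminus P)$.
Menger's theorem supplies the paths.

A cut divides $E$ into the edges $E_P$ meeting $P\setminus R$, the edges $E_Q$ meeting $Q\setminus R$, and the edges $E_R$ inside $R$.
The \emph{reflection} $\sigma_P$ consists of two copies of $(P,E_P)$ glued along $R$, with the two copies of $A$ as its distinguished subsets.
We define $\sigma_Q$ in the same way from $(Q,E_Q)$ and $B$.

If $\sigma$ is small, then $\sigma_P$ is a shape, because the paths show that every vertex of $R\setminus A$ meets an edge of $E_P$.
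The two copies of $P$ form a cut of $\sigma_P$.
The same statements hold for $\sigma_Q$.

A cut is \emph{symmetric} if $E_R=\emptyset$ and some isomorphism $(Q,E_Q)\to(P,E_P)$ fixes $R$ pointwise and takes $B$ to $A$.

\subsection{Strictly Convex Weights}

The next proof adapts Lov\'asz's observation that homomorphism counts determine a graph \cite{Lov}.

\begin{proposition}\label{prop:potential}
There are $\Phi$ with values in $[0,1]$ and $\gamma>0$, depending only on $d$ and $T$, such that every nonsymmetric cut of a small shape satisfies
\[
 \Phi(\sigma)\le\tfrac12\big(\Phi(\sigma_P)+\Phi(\sigma_Q)\big)-\gamma.
\]
\end{proposition}

\begin{proof}
Let $y_i$, $z_i$, and $W_{ij}=W_{ji}$, for $1\le i\le j\le T$, be independent and uniform on $[0,1]$.
For a diagram $\Gamma$, define
\[
 t(\Gamma)=\EE\sum_{\lambda:V\to[T]}\ \prod_{a\in I}y_{\lambda(a)}\prod_{a\notin I}z_{\lambda(a)}\prod_{ab\in E}W_{\lambda(a)\lambda(b)}>0.
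\]
Put $\Phi_0(\Gamma)=\log t(\Gamma)-K|I|$, where $K>4\max_\Gamma|\log t(\Gamma)|$.
There are finitely many diagrams and cuts.
It therefore suffices to prove $2\Phi_0(\sigma)<\Phi_0(\sigma_P)+\Phi_0(\sigma_Q)$ for nonsymmetric cuts, and then rescale $\Phi_0$ affinely into $[0,1]$.

The reflections have $2|A|-|A\cap R|$ and $2|B|-|B\cap R|$ terminals.
Since $A\cap B\subseteq R$, these numbers add up to $2|A\cup B|-|R\cap(A\triangle B)|$.
If $R$ meets $A\triangle B$, the strict inequality follows from the choice of $K$.

Otherwise $A\cap R=B\cap R=A\cap B$.
Then none of the three shapes has an edge between terminals, and all three have the same terminals in $R$.
For $\lambda:R\to[T]$, let $\mu_\lambda$ be the product of the vertex variables on $R$.
Let $F_{P,\lambda}$ be the sum, over extensions of $\lambda$ to $P$, of the product of the vertex variables on $P\setminus R$ and the edge variables on $E_P$.
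Define $F_{Q,\lambda}$ similarly. Then
\[
 t(\sigma)=\EE\sum_\lambda\mu_\lambda F_{P,\lambda}F_{Q,\lambda}\prod_{ab\in E_R}W_{\lambda(a)\lambda(b)},
 \qquad
 t(\sigma_P)=\EE\sum_\lambda\mu_\lambda F_{P,\lambda}^2,
\]
and likewise for $\sigma_Q$.
Cauchy--Schwarz gives $t(\sigma)^2\le t(\sigma_P)t(\sigma_Q)$.

Suppose that equality holds.
Then $E_R=\emptyset$, and $F_{P,\lambda}$ and $F_{Q,\lambda}$ are proportional polynomials for each $\lambda$.
Choose an injection $\lambda_P:P\to[T]$ and let $\lambda$ be its restriction to $R$.
The monomial that $\lambda_P$ contributes to $F_{P,\lambda}$ must be contributed to $F_{Q,\lambda}$ by some extension $\lambda_Q$.
Comparing vertex variables shows that $\lambda_Q$ maps $Q\setminus R$ bijectively onto $\lambda_P(P\setminus R)$, with terminals corresponding to terminals.
Comparing edge variables shows that $\lambda_P^{-1}\lambda_Q$ takes $E_Q$ onto $E_P$.
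So the cut is symmetric.
\end{proof}

\subsection{Decomposition of the Quadratic Form}

Let $u$ be a nonzero real vector indexed by the sets of size at most $d$.
To prove Proposition~\ref{prop:psd} we may assume that $u$ is supported on cliques.
For a shape $\sigma$, put
\[
 \beta(\sigma)=\delta^{|V|}\sum_{\phi:V\inj[n]}u(\phi A)\,u(\phi B)\,S_\phi(E).
\]
If $X$ and $Y$ are cliques, the indicator that $X\cup Y$ is a clique equals $\prod_{x\in X\setminus Y,\,y\in Y\setminus X}\frac12(1+S_{xy})$.
Expanding this product in \eqref{eq:moments} gives
\begin{equation}\label{eq:form}
 \sum_{X,Y}u(X)u(Y)\,\mathcal L[x^{X\cup Y}]=\sum_{\sigma\text{ small}}a_\sigma\, w(\sigma)\beta(\sigma).
\end{equation}
Every isomorphism class of small shapes occurs, and its coefficient $a_\sigma>0$ depends only on $\sigma$.

Define
\[
 \Lambda=\max_{\sigma\text{ small}}w(\sigma)|\beta(\sigma)|.
\]
The shapes with $V=A=B$ show that
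\begin{equation}\label{eq:lower}
 \Lambda\ge\frac{\delta^d\|u\|^2}{d+1}\ge\frac{\|u\|^2}{(d+1)n^d}>0.
\end{equation}

\begin{proposition}\label{prop:large}
Every shape, small or not, satisfies $w(\sigma)|\beta(\sigma)|\le\Lambda$.
\end{proposition}

\begin{proof}
Suppose that $|V|>T$.
Put $I=A\cup B$ and $h=|V\setminus I|$, so that $\eps h\ge 2d+2$.
For $\psi:I\inj[n]$, let $M(\psi)$ be the sum of $S_\phi(E)$ over all injections $\phi$ extending $\psi$.

Expand $\sum_\psi M(\psi)^2$ according to which nonterminal vertices of the two copies have the same image, and cancel repeated edges.
This gives $O(1)$ signed counts of graphs with at most $4T$ vertices.
If $j$ pairs of nonterminals are identified, the other $2(h-j)$ nonterminals keep all their edges and so are not isolated.
By \eqref{eq:iso}, that signed count has absolute value at most
\[
 n^{2d+j+2(1-\alpha)(h-j)}\le n^{2d+2(1-\alpha)h}.
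\]
Also $\sum_\psi u(\psi A)^2u(\psi B)^2=O(\|u\|^4)$.
By Cauchy--Schwarz, \eqref{eq:params}, and \eqref{eq:lower},
\[
 |\beta(\sigma)|=O\big(\delta^h n^{d+(1-\alpha)h}\|u\|^2\big)=O(n^{2d-\eps h}\Lambda)=O(n^{-2}\Lambda).
\]
Since $w(\sigma)\le n$, the claim follows.
\end{proof}

Given a cut and $\rho:R\inj[n]$, let
\[
 U_P(\rho)=\sum_{\substack{\phi:P\inj[n]\\ \phi|_R=\rho}}u(\phi A)S_\phi(E_P),
 \qquad
 U_Q(\rho)=\sum_{\substack{\phi:Q\inj[n]\\ \phi|_R=\rho}}u(\phi B)S_\phi(E_Q).
\]
The next statement plays the role of the analysis of intersection terms in \cite{BHKKMP}.

\begin{proposition}\label{prop:collide}
For every cut of every shape,
\[
 \delta^{|V|}\sum_{\rho}U_P(\rho)U_Q(\rho)S_\rho(E_R)=\beta(\sigma)+O(n^{-2\eps}\Lambda).
\]
\end{proposition}

\begin{proof}
Expand the left side according to the partial matching between $P\setminus R$ and $Q\setminus R$ that records which vertices have the same image.
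The empty matching contributes $\beta(\sigma)$.

Consider a matching with $j\ge1$ pairs.
Merge each pair and cancel repeated edges.
Call a vertex of the resulting graph \emph{free} if it is isolated and lies outside $A\cup B$, and let $i$ be the number of free vertices.
Delete the free vertices.
Also delete the edges inside $A$ or inside $B$, which contribute a factor of $1$ because $u$ is supported on cliques.
We obtain a shape $\sigma'$ with $|V|-j-i$ vertices.
The contribution of this matching has absolute value at most
\[
 \delta^{j+i}n^i|\beta(\sigma')|=\delta^jk^i|\beta(\sigma')|.
\]

We claim that $i\le j$.
An edge can cancel only if each of its endpoints is merged or belongs to $R$.
Hence every free vertex is merged or belongs to $R$.

Suppose that $r\in R$ is free, and follow its path backwards towards $A$.
The first edge has been cancelled, so the next vertex is merged.
If that vertex is free, the same argument applies again.
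Vertices of $A$ are not free, so we eventually reach a merged vertex that is not free.
The paths are disjoint, so different free vertices of $R$ lead to different such vertices.
Thus the number of free vertices in $R$ is at most the number of merged vertices that are not free, and $i\le j$.

By \eqref{eq:params}, $\delta^jk^i\le(\delta k)^j\le n^{-2\eps}$.
By Proposition~\ref{prop:large}, $|\beta(\sigma')|\le\Lambda$.
There are $O(1)$ matchings, so the proof is complete.
\end{proof}

\subsection{Final Steps}

\begin{proof}[Proof of Proposition~\ref{prop:psd}]
Let $\sigma$ be a small shape and choose a cut of it.

If the cut is symmetric, then $U_P=U_Q$ and $E_R=\emptyset$.
Proposition~\ref{prop:collide} expresses $\beta(\sigma)$ as a sum of squares plus an error, and gives $w(\sigma)\beta(\sigma)\ge-O(n^{-\eps}\Lambda)$.

Suppose that the cut is not symmetric.
Applying Propositions~\ref{prop:collide} and~\ref{prop:large} to $\sigma_P$, and using $w\le n^\eps$, we get
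\[
 \delta^{2|P|-|R|}\sum_\rho U_P(\rho)^2=\beta(\sigma_P)+O(n^{-2\eps}\Lambda)=O\big(\Lambda/w(\sigma_P)\big).
\]
The same holds for $Q$.
The exponents $2|P|-|R|$ and $2|Q|-|R|$ have average $|V|$.
So Proposition~\ref{prop:collide} for $\sigma$, Cauchy--Schwarz, and Proposition~\ref{prop:potential} give
\[
 w(\sigma)|\beta(\sigma)|=O\left(\frac{w(\sigma)}{\sqrt{w(\sigma_P)w(\sigma_Q)}}+n^{-\eps}\right)\Lambda=O(n^{-\eps\gamma}+n^{-\eps})\,\Lambda.
\]

In both cases $w(\sigma)\beta(\sigma)\ge-o(1)\Lambda$, uniformly in $u$.
A shape attaining the maximum that defines $\Lambda$ must therefore have $w(\sigma)\beta(\sigma)=\Lambda$.
It follows that \eqref{eq:form} is at least $(\min_\sigma a_\sigma-o(1))\Lambda>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
The empty diagram contributes between $1$ and $n^\eps$ to $\mathcal L[1]$.
Any other diagram without terminals has at least two vertices, so its contribution has absolute value at most $n^{\eps-\eps|V|}\le n^{-\eps}$.
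Hence $0<\mathcal L[1]\le2n^\eps$.

The diagram consisting of a single terminal contributes at least $k$ to $\sum_i\mathcal L[x_i]$.
Any other diagram with one terminal has at least two nonisolated vertices and at most one isolated vertex.
By \eqref{eq:iso}, its contribution has absolute value at most $kn^{-\eps}$.
Hence $\sum_i\mathcal L[x_i]\ge k/2$.

So $\tEE=\mathcal L/\mathcal L[1]$ is a pseudoexpectation of value at least $k/(4n^\eps)\ge n^{\alpha-3\eps}$.
\end{proof}

\section{Proofs of Signed Count Bounds}

\subsection{Tools from Number Theory}

We use $\ell$-adic sheaves and fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.
Besides the trace formula, constructibility and base change for $R^i\pi_!$, and the Grothendieck--Ogg--Shafarevich formula, we need the following results.

\begin{theorem}[Deligne {\cite[3.3.1, 3.4.1]{Del}}]\label{thm:deligne}
Let $\pi$ be a morphism of varieties over a finite field, and let $\mathcal F$ be mixed of weights at most $a$.
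Then $R^i\pi_!\mathcal F$ is mixed of weights at most $a+i$.
The irreducible constituents of a lisse mixed sheaf on a smooth connected variety are pure.
\end{theorem}

\begin{theorem}[Katz {\cite[Theorem 12]{Kat}}]\label{thm:katz}
Let $X\subset\Aff^M$ be a hypersurface over a finite field and let $h$ be a polynomial, both of degree at most $\Delta\ge1$.
The total dimension of the compactly supported geometric cohomology of the Artin--Schreier sheaf of $h$ on $X$ is at most $(2\Delta)^{C(M)}$.
\end{theorem}

The following passage from an average bound to a pointwise bound is standard in spirit.
Xu \cite{Xu} uses a related moment argument to stratify character sums.

\begin{proposition}\label{prop:pointwise}
Let $U$ be a smooth, geometrically connected variety of dimension $e$ over a finite field $F_0$.
Let $t(F,x)$ be a signed sum of trace functions of lisse mixed sheaves on $U$ of total rank at most $B$.
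Suppose that
\[
 \sum_{x\in U(F)}|t(F,x)|=O(|F|^{e+a})
\]
as $F$ ranges over the finite extensions of $F_0$.
Then $|t(F,x)|\le B|F|^a$ for all such $F$ and all $x\in U(F)$.
\end{proposition}

\begin{proof}
Write $t=\sum_j n_jt_j$.
Here the $n_j$ are nonzero integers, and the $t_j$ are the trace functions of pairwise nonisomorphic irreducible sheaves $\mathcal F_j$ with $\sum_j|n_j|\operatorname{rank}\mathcal F_j\le B$.
We may assume that the sum is nonempty.
Each $\mathcal F_j$ is pure. Let $2a_0$ be the largest weight, so that $|t|\le B|F|^{a_0}$.
It suffices to show that $a_0\le a$.

Let $t^*$ be $|F|^{-a_0}$ times the sum of the terms of weight $2a_0$.
Then $|t^*|\le B$, and $|F|^{-a_0}t=t^*+o(1)$ uniformly as $r=[F:F_0]\to\infty$.
For $\mathcal F_i$ and $\mathcal F_j$ of weight $2a_0$, the trace formula and Theorem~\ref{thm:deligne} give
\[
 |F|^{-e-2a_0}\sum_{x\in U(F)}t_i(F,x)\overline{t_j(F,x)}
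 =\Tr\big(\mathrm{Frob}^r\mid(\mathcal F_i\otimes\mathcal F_j^\vee)_{\pi_1^{\rm geom}}\big)+o(1).
\]
The eigenvalues on the right have modulus one, so the Ces\`aro mean over $r$ is the multiplicity of the eigenvalue $1$.
A tensor product of semisimple representations in characteristic zero is semisimple.
By Schur's lemma, this multiplicity is therefore $\mathbf 1\{i=j\}$.

It follows that $|F|^{-e}\sum_x|t^*|^2\ge\frac12$ for infinitely many $r$.
For those $r$ we have $|F|^{-e}\sum_x|t^*|\ge1/(2B)$, and the hypothesis forces $a_0\le a$.
\end{proof}

\begin{proposition}\label{prop:curve}
Let $F_0$ be a finite field of characteristic two.
Let $X\subset\Aff^M$ be a hypersurface over $F_0$ and let $h\in F_0[x_1,\dots,x_M,b]$, both of degree at most $\Delta\ge1$.
Put
\[
 t(F,b)=\sum_{x\in X(F)}(-1)^{\Tr_{F/\FF_2}h(x,b)},
\]
and suppose that $\sum_{b\in F}|t(F,b)|=O(|F|^{1+a})$ over the finite extensions $F$ of $F_0$.
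There is $B=(2\Delta)^{C'(M)}$ such that $|t(F,b)|\le B|F|^a$ whenever $b\in F$ has degree greater than $3B$ over $F_0$.
\end{proposition}

\begin{proof}
Let $\mathcal R_i$ be the $i$th direct image with compact support of the Artin--Schreier sheaf of $h$ under $X\times\Aff^1\to\Aff^1$.
Then $t$ is the alternating sum of the trace functions of the $\mathcal R_i$.
Choose $B$ by Theorem~\ref{thm:katz} to bound the total cohomology of $X\times\Aff^1$ and of each fiber.
The generic ranks $r_i$ of the $\mathcal R_i$ satisfy $\sum_ir_i\le B$.

Write $h_i^j=\dim H_c^j(\Aff^1_{\overline{F_0}},\mathcal R_i)$.
The punctual subsheaf of $\mathcal R_i$ is supported on at most $h_i^0$ points.
At each point where the quotient by this subsheaf is not lisse, its stalk has dimension less than $r_i$.
By the Grothendieck--Ogg--Shafarevich formula, there are at most $r_i+h_i^1$ such points.

The only possible differentials in the Leray spectral sequence go from $H_c^0$ to $H_c^2$, and $h_i^2\le r_i$.
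Therefore $\sum_i(h_i^0+h_i^1)\le B+\sum_ir_i\le2B$.

So all the $\mathcal R_i$ are lisse outside a Galois-stable set of at most $3B$ points.
An element of degree greater than $3B$ cannot belong to this set.
Apply Proposition~\ref{prop:pointwise} to its complement.
\end{proof}

\subsection{Second Moment Bound}

In the rest of this section, $H$ has $v\ge2$ vertices, none of them isolated, and $K=4|E(H)|^2$.
We abbreviate $Z_H(G(F,c))$ to $Z_H(F;c)$.

\begin{proposition}\label{prop:moment}
Let $F$ be any finite field, let $N\ge K$, and fix $c_{K+1},\dots,c_N\in F$.
If $c_1,\dots,c_K$ are independent and uniform in $F$, then $\EE\,Z_H(F;c)^2=O_H(|F|^v)$.
\end{proposition}

\begin{proof}
Distinct unordered pairs $\{x,y\}$ give distinct points $(x+y,xy)$.
Polynomials of total degree less than $r$ interpolate arbitrary values at any $r$ points of the plane, and they are spanned by the first $r(r+1)/2\le r^2$ monomials.
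So the values of $f_c$ on any $2|E(H)|$ or fewer pairs with $x\ne y$ are independent and uniform.

The mean of $s_F$ has absolute value at most $1/|F|$. Hence
\[
 \EE\,Z_H(F;c)^2\le\sum_{\phi,\psi:V(H)\inj F}|F|^{-|\phi E(H)\,\triangle\,\psi E(H)|}.
\]
There are $O_H(|F|^{v+j})$ pairs $(\phi,\psi)$ in which each image has exactly $j$ vertices outside the other.
Since $H$ has no isolated vertices, each copy then has at least $j/2$ edges outside the other.
Each such pair therefore contributes at most $|F|^{-j}$.
\end{proof}

\subsection{Explicit Coefficients in Characteristic Two}

We now fix the coefficients one at a time.
Using algebraic elements of large degree in place of indeterminates is a familiar device in algebraic complexity; see \cite{SS}.

\begin{theorem}\label{thm:counts}
There is a constant $C_H$ such that, for all $N\ge C_H$ and all admissible $m$,
\[
 |Z_H(G_{m,N})|\le N^{C_H}n^{v/2}.
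\]
\end{theorem}

\begin{proof}
Use the notation of Definition~\ref{def:graph}, with $N\ge K$.
For $0\le j\le K$ and a finite extension $F$ of $F_{j+1}$, put
\[
 \Sigma_j(F)=\sum_{b_1,\dots,b_j\in F}Z_H(F;b_1,\dots,b_j,c_{j+1},\dots,c_N)^2.
\]
Proposition~\ref{prop:moment} gives $\Sigma_K(F)=O(|F|^{v+K})$.

Suppose that $j\ge1$ and $\Sigma_j(F)=O(|F|^{v+j})$ for all finite $F\supseteq F_{j+1}$. Consider
\[
 t(F,b)=\sum_{b_1,\dots,b_{j-1}\in F}Z_H(F;b_1,\dots,b_{j-1},b,c_{j+1},\dots,c_N)^2\ge0.
\]
Expanding the square gives an exponential sum over $b_1,\dots,b_{j-1}$ and two tuples $x,x'\in F^v$, each with distinct coordinates.
We encode distinctness with one more variable $z$ and the equation $z\prod_{r<s}(x_r-x_s)(x'_r-x'_s)=1$.
The phase is a polynomial over $F_{j+1}$ of degree at most $2N+1$.
The number of variables is bounded in terms of $H$ alone.

Since $\sum_bt(F,b)=\Sigma_j(F)$, Proposition~\ref{prop:curve} applies with $a=v+j-1$ and $B=N^{O_H(1)}$.
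The extension $F_j/F_{j+1}$ is cyclic of degree $2^N$, and $c_j$ lies outside its largest proper intermediate field.
So $c_j$ has degree $2^N$ over $F_{j+1}$, which exceeds $3B$ for large $N$.
Therefore
\[
 \Sigma_{j-1}(F)=t(F,c_j)\le B|F|^{v+j-1}\qquad\text{for all finite }F\supseteq F_j.
\]
By downward induction on $j$, we reach $Z_H(G_{m,N})^2=\Sigma_0(F_1)\le Bn^v$.
\end{proof}

\subsection{Final Steps}

In both proofs we may assume $\eps<\frac12$.
We use Theorem~\ref{thm:criterion} with $\alpha=\frac12-\frac\eps4$ and with $\frac\eps4$ in place of $\eps$, and let $L$ be the constant it provides.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $N^2\le\log_2\log_2n$.
By Theorem~\ref{thm:counts}, $G_{m,N}$ is therefore $(\alpha,L)$-balanced once $N$ is large.
This proves the SOS lower bound.

The adjacency matrix of $G_{m,N}$ over $\FF_2$ has entries $\Tr f_c(x,y)$, including on the diagonal.
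Write $f_c(x,y)=\sum_{i=0}^{N+1}x^ig_i(y)$.
Each matrix $(\Tr(x^ig_i(y)))_{x,y}$ has rank at most $m$, so the adjacency matrix has rank at most $(N+2)m$.
On a clique of size $r$ it restricts to the all-ones matrix minus the identity, which has rank at least $r-1$.
Thus $r\le(N+2)m+1$.

The statement about edge density is Theorem~\ref{thm:counts} for a single edge.
The upper bound $\SOS_{2d}\le n^{1/2+o(1)}$ is proved in Corollary~\ref{cor:norms}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Fix $N\ge L^4$ and a graph $H$ as above with $v\le L$, so that $N\ge K$.
In odd characteristic,
\[
 s_F(z)=\#\{y\in F:y^2=z\}-1-\mathbf 1\{z=0\}.
\]
So $Z_H(F;c)$ is a signed sum of point counts of the fibers above $c$ of finitely many schemes of finite type over $\Aff^N_{\ZZ[1/2]}$.
The corresponding sheaves $R^i\pi_!\mathbb Q_2$ are constructible.
They are therefore lisse on an open set $\{D_H\ne0\}$, for some nonzero $D_H\in\ZZ[c_1,\dots,c_N]$.
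Their total rank $B_H$ on this set does not depend on $p$.

Let $p$ be odd, with $D_H$ nonzero modulo $p$.
Proposition~\ref{prop:moment} and Cauchy--Schwarz give $\sum_{c\in F^N}|Z_H(F;c)|=O(|F|^{N+v/2})$ for all finite $F\supseteq\FF_p$.
By Proposition~\ref{prop:pointwise},
\[
 |Z_H(\FF_p;c)|\le B_H\,p^{v/2}\qquad\text{whenever }D_H(c)\ne0.
\]
Take $D=\prod_HD_H$.
For large $p$ and $D(c)\neq0$, the graph $G(\FF_p,c)$ is $(\alpha,L)$-balanced, and the theorem follows.
\end{proof}

\section{The Number of Coefficients Must Grow}\label{sec:opt}

We bounded the clique number by the rank over $\FF_2$.
SOS can use a weaker form of the same information.

\begin{proposition}
If the adjacency matrix of $G$ has rank $r$ over $\FF_2$ and $d$ is a power of two, then $\SOS_{2d}(G)\le d\,2^{r/d}$.
In particular, $\SOS_{2d}(G_{m,N})\le d\,n^{(N+2)/d}$.
\end{proposition}

\begin{proof}
Let $a_X$ be the sum over $\FF_2$ of the rows indexed by $X$.
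Suppose that $X\neq Y$ have the same size and $X\cup Y$ is a clique.
At any vertex of $X\triangle Y$, the vector $a_X+a_Y$ has coordinate $|X\triangle Y|-1$, which is odd.
So $a_X\ne a_Y$.

For $j\le d$ and $a$ in the row space, put $g=\sum_{|X|=j,\ a_X=a}x^X$.
By the previous paragraph, $\tEE[g]=\tEE[g^2]\ge\tEE[g]^2$, so $\tEE[g]\le1$.
Summing over $a$ gives $\sum_{|X|=j}\tEE[x^X]\le2^r$.

In $(\sum_ix_i)^d$, the coefficient of $x^X$ is the number of surjections from $[d]$ onto $X$.
These numbers, taken once for each size $|X|\le d$, add up to at most $d^d$.
Repeated Cauchy--Schwarz now gives $(\tEE\sum_ix_i)^d\le\tEE(\sum_ix_i)^d\le d^d2^r$.
\end{proof}

So no family of rank $O(\log n)$ has value $n^{1/2-o(1)}$ at all constant degrees.
Theorem~\ref{thm:main} shows that rank exceeding $\log n$ by an arbitrarily slowly growing factor is enough.

\section{Derandomizing General Graph Matrix Norm Bounds}\label{sec:norms}

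In this section $G=G_{m,N}$ runs through a sequence with $N\to\infty$, and $G'\sim\mathcal G(n,\frac12)$.

\begin{proposition}\label{prop:transfer}
Let $g$ be a real polynomial of bounded degree in the edge signs that is invariant under permutations of the vertices.
Its coefficients may depend on $n$.
Then $|g(G)|\le n^{o(1)}(\EE\,g(G')^2)^{1/2}$.
\end{proposition}

\begin{proof}
We can write $g=\sum_Ha_HZ_H$, summed over boundedly many nonisomorphic graphs without isolated vertices, including the empty graph.
The random variables $Z_H(G')$ are orthogonal, and $\EE Z_H(G')^2=\Theta(n^{|V(H)|})$.
Apply Theorem~\ref{thm:counts} and Cauchy--Schwarz.
\end{proof}

Let $\sigma=(V,E,A,B)$ be any fixed graph with two vertex subsets and no isolated vertex outside $A\cup B$.
Its \emph{graph matrix} $M_\sigma(G)$ has rows and columns indexed by the injections of $A$ and of $B$ into $[n]$.
An entry is the sum of $S_\phi(E)$ over the injections $\phi$ that extend both its row index and its column index.

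\begin{corollary}\label{cor:norms}
Let $s$ be the minimum size of a vertex set meeting all paths from $A$ to $B$. Then
\[
 \|M_\sigma(G)\|\le n^{(|V|-s)/2+o(1)}.
\]
Moreover, $\SOS_{2d}(G)\le n^{1/2+o(1)}$ for all $d\ge1$.
\end{corollary}

\begin{proof}
Put $\kappa=(|V|-s)/2$.
By \cite{AMP}, $\|M_\sigma(G')\|\le n^\kappa\log^{O(1)}(n/\eta)$ with probability at least $1-\eta$.
The norm is always at most $n^{O(1)}$, so $\EE\|M_\sigma(G')\|^{4r}\le n^{4r\kappa+o(1)}$ for each fixed $r$.

Apply Proposition~\ref{prop:transfer} to $g=\operatorname{tr}\big((M_\sigma M_\sigma^\top)^r\big)$.
This gives $\|M_\sigma(G)\|^{2r}\le n^{|A|+2r\kappa+o(1)}$.
Since $r$ is arbitrary, the first claim follows.

For a single edge, the first claim says that $\|S\|\le n^{1/2+o(1)}$, where $S$ has zero diagonal.
For any pseudoexpectation of value $k$, the clique constraints give
\[
 k^2\le\tEE\Big[\Big(\sum_ix_i\Big)^2\Big]=\tEE[x^\top Sx]+k\le(\|S\|+1)\,k.
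\]
This proves the second claim.
\end{proof}

\end{document}
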